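\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newcommand{\form}[1]{\langle #1\rangle}
\newcommand{\ii}{\mathfrak{i}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Num}{\mathrm{N}}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\St}{\mathrm{St}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Pfister divisors of low-dimensional forms in $I^n$]{On Pfister divisors of low-dimensional forms in $I^n$ in characteristic not 2}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a field of characteristic not $2$. An anisotropic quadratic form of dimension $2^n+2^{n-1}$ with Witt class in $I^n(F)$ is expected to be the product of an $(n-2)$-fold Pfister form and an Albert form. Scully has proved the analogous statement for symmetric bilinear forms in characteristic $2$. In characteristic not $2$, no case with $n\geq 5$ was known, even up to extensions of odd degree. We prove the conjecture for every $n$ up to an extension of odd degree. Over $F$ itself, we show that the forms in question are determined up to similarity by their classes modulo $I^{n+1}(F)$, and that they split over a quadratic extension when $n\geq 3$. We also prove, with no extension of scalars, that every anisotropic form of dimension $2^n$ with first Witt index $2^{n-2}$ is divisible by an $(n-2)$-fold Pfister form. The main tool is a characteristic class for families of anisotropic forms, with values in the numerical Chow ring modulo $2$.
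\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a field of characteristic not $2$, and let $I^n(F)$ be the $n$th power of the fundamental ideal of its Witt ring. The smallest non-zero anisotropic forms with class in $I^n(F)$ are the scalar multiples of $n$-fold Pfister forms. By work of Vishik and Karpenko (\cite{Vishik1,Karpenko1}), the next dimension that occurs is $2^n+2^{n-1}$. Examples in this dimension are obtained by multiplying Pfister forms with \emph{Albert forms}, that is, $6$-dimensional forms with class in $I^2(F)$. It is expected that there are no others.

\begin{conjecture}\label{CONJ}
Let $n\geq 2$, and let $q$ be an anisotropic quadratic form of dimension $2^n+2^{n-1}$ over $F$ with $[q]\in I^n(F)$. Then $q\simeq\pi\otimes\sigma$, where $\pi$ is an $(n-2)$-fold Pfister form and $\sigma$ is an Albert form.
\end{conjecture}

The case $n=3$ is a 1966 theorem of Pfister (\cite{Pfister}). The conjecture was formulated for $n=4$ by Hoffmann (\cite{Hoffmann2}); see \cite{Lorenz,Scully,HOR} for the general statement and for special classes of fields. In \cite{Scully}, Scully proved its analogue for symmetric bilinear forms in characteristic $2$, using the quasilinear quadratic forms peculiar to that setting. In characteristic not $2$, the closest earlier work is that of Harvey and Karpenko (\cite{HK}). They showed that for $n\geq 3$ the form $q$ splits over an extension whose degree is twice an odd number, and deduced the case $n=4$ up to an extension of odd degree. Our main result is that the latter conclusion holds for all $n$.

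\begin{theorem}\label{THMmain}
Let $q$ be as in Conjecture \ref{CONJ}. Then there is a finite extension $E/F$ of odd degree such that $q_E$ is the product of an $(n-2)$-fold Pfister form and an Albert form. In particular, Conjecture \ref{CONJ} holds for all $n$ over any field with no non-trivial extension of odd degree.
\end{theorem}

From this we obtain two results over $F$ itself. The first extends to all $n$ Jacobson's theorem that an Albert form is determined up to similarity by its Clifford algebra. In the language of \cite{Lorenz}, it shows that every field has the property $\mathrm{Sim}(n)$.

\begin{corollary}\label{CORsimilar}
Two forms as in Conjecture \ref{CONJ} are similar if and only if they are congruent modulo $I^{n+1}(F)$.
\end{corollary}

The second removes the odd factor from the theorem of Harvey and Karpenko.

\begin{theorem}\label{THMquadratic}
If $n\geq 3$, then every form as in Conjecture \ref{CONJ} becomes hyperbolic over a quadratic extension of $F$.
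\end{theorem}

By a reduction due to Hoffmann (\cite{Hoffmann2}), Theorem \ref{THMquadratic} allows one to take $E=F$ in Theorem \ref{THMmain} when $n=4$. For $n\geq 5$ we have not been able to remove the extension, so Conjecture \ref{CONJ} is not proved here over arbitrary fields (see Remark \ref{REModd}).

The same method completely solves a companion problem, on forms whose first Witt index $\ii_1$ is a quarter of their dimension. Scully settled the quasilinear version in \cite[Thm. 5.4]{Scully}. The non-singular version was known only for $n\leq 4$ (see \cite[Rem. 5.6]{Scully}).

\begin{theorem}\label{THMquarter}
Let $n\geq 2$, and let $q$ be an anisotropic quadratic form of dimension $2^n$ over $F$ with $\ii_1(q)=2^{n-2}$. Then $q$ is divisible over $F$ by an $(n-2)$-fold Pfister form.
\end{theorem}

Both problems belong to the classification of forms of height $2$, begun by Knebusch in \cite{Knebusch}. Kahn conjectured in \cite{Kahn} that an even-dimensional anisotropic form of height $2$ is excellent, or is the product of a Pfister form with either a $4$-dimensional form or an Albert form. Vishik showed in \cite{Vishik1} that the dimension and Witt indices are always those of one of these three types. Theorems \ref{THMquarter} and \ref{THMmain} supply the conjectured structure for the two non-excellent types, the second up to an extension of odd degree.

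We construct the Pfister divisor one factor at a time. In outline, the argument is as follows. Suppose that $q$ is divisible by a Pfister form $\pi$ which cannot be enlarged. The subforms $\rho=\pi\otimes\form{1,\beta}$ of $q$ vary in a family over a projective space $P$, and over each rational point of $P$ the largest multiples of $\rho$ inside $q$ have the same dimension. We show that these multiples then behave like the fibres of a subbundle of a trivial bundle on $P$. We compute the characteristic class of this would-be subbundle, and find that its complement has a non-zero class in a degree exceeding its rank.

The multiples of $\rho$ are produced in \S\ref{SECmultiples} using a theorem of Colliot-Th\'el\`ene and Levine. The characteristic classes are defined in \S\ref{SECclasses}, where the idea of discarding cycles without points of odd degree is taken from Vishik's theory of isotropic motives (\cite{Vishik2}). The main argument occupies \S\ref{SECenlarging}, and the results above are deduced in \S\S\ref{SECproofs} and \ref{SECquadratic}.

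\section{Preliminaries}

All fields have characteristic not $2$, and quadratic forms are non-degenerate except in Theorem \ref{THMCTL}. Standard facts quoted without reference can be found in \cite{EKM}.

\subsection{Quadratic Forms and Pfister Multiples}
Let $K$ be a field. We write $D(\phi)$ for the set of non-zero values of a form $\phi$ over $K$, and $\psi\subset\phi$ if $\psi$ is isometric to a subform of $\phi$. If $\phi$ is anisotropic of dimension $\geq 2$, then $K(\phi)$ is the function field of its projective quadric, and $\ii_1(\phi)$ is the least positive Witt index of $\phi$ over an extension of $K$. We count $\form{1}$ as a Pfister form. For a Pfister form $\pi$, a \emph{$\pi$-multiple} is a form $\pi\otimes\sigma$, possibly of dimension $0$. We use Witt cancellation and Springer's theorem on extensions of odd degree freely, along with the following facts.

\begin{itemize}
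\item[(Q1)] If $\pi$ is a Pfister form, then $D(\pi)$ is a group, and $a\pi\simeq\pi$ for $a\in D(\pi)$. If $\phi$ is a $\pi$-multiple and $a\in D(\phi)$, then $\phi\simeq a\pi\perp\phi_1$ for a $\pi$-multiple $\phi_1$. Hence the complement of one $\pi$-multiple in another is a $\pi$-multiple.
\item[(Q2)] Let $\phi$ be anisotropic, and let $\pi$ be an anisotropic Pfister form of dimension $\geq 2$. Then $\phi_{K(\pi)}$ is hyperbolic if and only if $\phi$ is a $\pi$-multiple. If $\phi$ is isotropic over $K(\sqrt a)$, then $c\form{1,-a}\subset\phi$ for some $c\in K^\times$.
\item[(Q3)] If $\phi_{K(\psi)}$ is isotropic, then $\phi$ is isotropic over every extension of $K$ over which $\psi$ is.
\item[(Q4)] If $K$ is infinite and $\phi_1,\phi_2$ are non-zero, then every element of $D(\phi_1\perp\phi_2)$ is the sum of an element of $D(\phi_1)$ and an element of $D(\phi_2)$.
\end{itemize}

We also need the first two dimension gaps in $I^n$, due to Arason and Pfister and to Vishik, respectively.

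\begin{theorem}[see \cite{Karpenko1}]\label{THMgap}
A non-zero anisotropic form of dimension $<2^n+2^{n-1}$ with class in $I^n(K)$ is similar to an $n$-fold Pfister form.
\end{theorem}

\subsection{Systems of Quadratic Forms}
The following version of the Amer--Brumer theorem is due to Colliot-Th\'el\`ene and Levine.

\begin{theorem}[{\cite[Th\'eor\`eme 3]{CTL}}]\label{THMCTL}
Let $f_0,\dots,f_r$ be possibly degenerate quadratic forms over $K$, not all zero, in at least $r+2$ variables. If $f_0+t_1f_1+\cdots+t_rf_r$ has a non-trivial zero over the rational function field $K(t_1,\dots,t_r)$, then the $f_i$ have a common non-trivial zero over an extension of $K$ of odd degree.
\end{theorem}

\subsection{Numerical Chow Rings}\label{SUBSECnumerical}
Throughout the article, $k$ denotes a field all of whose finite extensions have $2$-power degree. Such a field is perfect. Every field has an extension of this kind which is a union of finite extensions of odd degree.

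A \emph{variety} is a connected smooth projective $k$-scheme. A \emph{cover} is a surjective, generically finite morphism of varieties of odd degree. By Gabber's theorem (\cite[Thm. 2.1]{IT}), every integral projective $k$-scheme receives a surjective, generically finite morphism of odd degree from a variety. We apply this to normalizations and blow-ups. Thus, by passing to a cover of a variety $Z$, we may enlarge $k(Z)$ to contain a given extension of odd degree, and we may make finitely many non-zero coherent fractional ideals invertible.

Let $\Num(Z)$ be the quotient of the graded ring $\mathrm{CH}(Z)/2$ by the kernel of the pairing $(a,b)\mapsto\deg(ab)\in\mathbb{F}_2$. By the projection formula, pull-backs and push-forwards descend to $\Num$. For a cover $\mu$ we have $\mu_*\mu^*=\mathrm{id}$, so \emph{identities in $\Num(Z)$ may be checked on a cover}.

A cycle supported on a closed subset without $k$-points is zero in $\Num(Z)$, since all closed points of that subset have even degree. Call an open subset of $Z$ \emph{large} if it contains $Z(k)$. By the localization sequence, a class in $\mathrm{CH}(Z)/2$ that vanishes on a large open subset is zero in $\Num(Z)$. Also, $\Num(Z)\neq 0$ if and only if $Z(k)\neq\emptyset$, so the latter property passes to covers.

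The next lemma rests on the known fact that Steenrod operations respect numerical equivalence (cf. \cite{Vishik2}).

\begin{lemma}\label{LEMsteenrod}
For every $y\in\Num^1(Z)$, there is a ring endomorphism $\St$ of $\Num(Z)$ such that $\St(\lambda)=\lambda^2+y\lambda$ for all $\lambda\in\Num^1(Z)$.
\end{lemma}
\begin{proof}
The total cohomological Steenrod operation $\Sq$ is a ring automorphism of $\mathrm{CH}(Z)/2$ satisfying $\deg(c(T_Z)^{-1}\Sq(a))=\deg(a)$ (\cite[\S\S 60--61]{EKM}). Any class $b$ can be written as $c(T_Z)^{-1}\Sq(b')$, and then $\deg(\Sq(a)b)=\deg(ab')$. Hence $\Sq$ descends to $\Num(Z)$. For $a\in\Num^i(Z)$, set $\St(a):=\sum_{l=0}^i\Sq^l(a)y^{i-l}$. As $\Sq^l(a)=0$ for $l>i$, the Cartan formula shows that $\St$ is multiplicative.
\end{proof}

\begin{lemma}\label{LEMdescent}
Let $\mu\colon Z\to P$ be a cover, and let $a\in\Num(Z)$. Suppose that $h_1^*a=h_2^*a$ for all morphisms of varieties $h_1,h_2\colon T\to Z$ with $\mu h_1=\mu h_2$. Then $a=\mu^*\mu_*a$.
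\end{lemma}
\begin{proof}
Let $\delta\in\mathrm{CH}(Z\times Z)/2$ be the pull-back of the diagonal of $P$. It is represented by a cycle supported on $Z\times_PZ$. By Gabber's theorem, it is therefore a sum of classes $(h_1,h_2)_*[T]$ with $\mu h_1=\mu h_2$. For all $a',b\in\Num(Z)$ we have $\deg(\delta\cdot(a'\times b))=\deg(\mu_*a'\cdot\mu_*b)$. The hypothesis now gives
$$\deg(\mu^*\mu_*a\cdot b)=\deg(\delta\cdot(a\times b))=\deg(\delta\cdot(1\times ab))=\deg(ab)$$
for all $b$, as required.
\end{proof}

\section{Pfister Multiples over Function Fields of Pfister Forms}\label{SECmultiples}

For $\pi$-multiples, the function field of $\pi\otimes\form{1,\beta}$ plays the role of a quadratic extension. More precisely, the last assertion of (Q2) has the following analogue.

\begin{proposition}\label{PROPmultiples}
Let $K$ be an infinite field, $\pi$ a Pfister form of dimension $d$ over $K$, and $\beta\in K^\times$ such that $\rho:=\pi\otimes\form{1,\beta}$ is anisotropic. Let $\phi$ be an anisotropic $\pi$-multiple whose Witt index over $K(\rho)$ is at least $jd$. Then, over some extension of $K$ of odd degree, $\phi$ contains a $\rho$-multiple of dimension $2jd$.
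\end{proposition}
\begin{proof}
Splitting off a summand $c\rho$ leaves a $\pi$-multiple and lowers the Witt index over $K(\rho)$ by $d$. We may therefore assume that $j=1$. Since $\pi$ remains anisotropic over $K(\rho)$, we have $\dim\phi\geq 2d$.

Let $A$ be a diagonal Gram matrix of $\nu:=\pi\perp\form{\beta}$, and let $T_0,\dots,T_r$ be a basis of the space of symmetric matrices $T$ of size $d+1$ with $\mathrm{tr}(TA)=0$. For a $(d+1)$-tuple $v$ of vectors in the space of $\phi$, with Gram matrix $G(v)$, set $f_i(v):=\mathrm{tr}(T_iG(v))$. These are quadratic forms in at least $(d+1)^2\geq r+2$ variables.

Suppose that the $f_i$ have a common non-trivial zero $v$ over an extension of odd degree. Then $G(v)=cA$, and $c\neq 0$ by anisotropy. Thus $c\pi\perp\form{c\beta}\subset\phi$ over this extension, and (Q1) gives $c\rho\subset\phi$. By Theorem \ref{THMCTL}, it now suffices to show that $T\otimes\phi$ is isotropic over $L:=K(t_1,\dots,t_r)$, where $T$ is the form with matrix $T_0+\sum t_iT_i$. Note that $T$ is non-degenerate, because the span of the $T_i$ contains invertible diagonal matrices.

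Since $\mathrm{tr}(TA)=0$, the form $T\otimes\nu=(T\otimes\pi)\perp\beta T$ is isotropic. Hence there is $u\in D(T)$ with $-\beta u\in D(T\otimes\pi)$. Writing $T\simeq\form{u}\perp T'$, we get $-\beta u=u\pi(z)+u'$ for a vector $z$ and a value $u'$ of $T'\otimes\pi$. The element $g:=\pi(z)+\beta=\nu(z,1)$ is non-zero because $\nu_L$ is anisotropic, and $u'=-ug$. By (Q1), we have $T\otimes\pi\simeq(\form{u,-ug}\perp T'')\otimes\pi$ for some $T''$. As $\phi$ is a $\pi$-multiple, it follows that
$$u(\phi\perp-g\phi)\subset T\otimes\phi.$$
Finally, $\nu_L$ has a binary subform $\form{1,-a}$ that represents $g$. By (Q3), $\phi$ is isotropic over $L(\sqrt a)$, so $c\form{1,-a}\subset\phi_L$ for some $c\in L^\times$. Then $\phi_L$ represents both $c$ and $cg$, and so $\phi\perp-g\phi$ is isotropic.
\end{proof}

\section{Characteristic Classes of Definite Forms}\label{SECclasses}

In this section, $Z$ is a variety with $Z(k)\neq\emptyset$, and $K=k(Z)$. We keep these names when passing to a cover. The classes we define are analogous to the Stiefel--Whitney classes of a real vector bundle with a positive definite metric.

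\subsection{Places and Lattices}
A \emph{place} is a valuation $v$ of $K$, of any rank, which is trivial on $k$ and has residue field $k$. We write it multiplicatively as $|\cdot|$, with valuation ring $\OO_v=\{a:|a|\leq 1\}$. The centre of a place is a $k$-point of $Z$. Since $Z$ is smooth, every $k$-point is the centre of a place. Places of a cover restrict to places of $Z$.

A \emph{lattice} in a $K$-vector space $V$ is a vector bundle $\mathcal{E}$ on $Z$ with generic fibre $V$. For a place $v$ with centre $x$, we set $\mathcal{E}_v:=\OO_v\mathcal{E}_x\subset V$. For a divisor $B$ on $Z$, we write $|B|$ for the value of a local equation of $B$ at $x$. Thus $\OO(-B)_v=\{a\in K:|a|\leq|B|\}$.

\begin{lemma}\label{LEMlattices}
Let $\mathcal{E}$ and $\mathcal{E}'$ be lattices in $V$ and $V'$, and let $u\colon V\to V'$ be a linear map with $u(\mathcal{E}_v)=\mathcal{E}'_v$ for all places $v$. After passing to a cover, $u$ is a surjective morphism of vector bundles $\mathcal{E}\to\mathcal{E}'$ over a large open subset.
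\end{lemma}
\begin{proof}
The hypothesis is preserved by covers. We may thus assume that the fractional ideal $J$ generated by $1$ and the local matrix coefficients of $u$ is invertible. Let $x\in Z(k)$, let $v$ be a place centred at $x$, and let $g$ generate $J_x$. Then $g^{-1}\in\OO_{Z,x}$, while $g\in\OO_v$ by hypothesis. Hence $g$ is a unit at $x$, and $u$ is regular there. The fibre of $u$ at $x$ is the reduction of $\mathcal{E}_v\to\mathcal{E}'_v$, so it is surjective.
\end{proof}

\subsection{Definite Forms}
We call a form $\xi$ over $K$ \emph{definite} if its space has a lattice $\mathcal{E}$ such that, for every $x\in Z(k)$, we have $\xi(\mathcal{E}_x)\subset\OO_{Z,x}$ and the induced form on the fibre at $x$ is anisotropic. For example, $\phi_K$ is definite for every anisotropic form $\phi$ over $k$. Definite forms remain definite on covers.

Let $v$ be a place centred at $x$. If a vector $z$ has coordinates $z_i$ in a basis of $\mathcal{E}_x$, then anisotropy of the fibre gives
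\begin{equation}\label{EQnorm}
|\xi(z)|=\max_i|z_i|^2.
\end{equation}
In particular, $\xi$ is anisotropic. Non-zero pairwise orthogonal vectors of an anisotropic space are linearly independent. After scaling and reducing modulo the maximal ideal of $\OO_v$, this shows that
\begin{equation}\label{EQmax}
|\xi(e_1)+\cdots+\xi(e_r)|=\max_i|\xi(e_i)|\quad\text{for pairwise orthogonal vectors }e_i.
\end{equation}
By \eqref{EQnorm}, $\mathcal{E}_v=\{z:|\xi(z)|\leq 1\}$ does not depend on the choice of $\mathcal{E}$. Lemma \ref{LEMlattices} therefore shows that the total Chern class
$$w(\xi):=c(\mathcal{E})\in\Num(Z)$$
depends only on the isometry class of $\xi$. It is compatible with covers, and its components of degree $>\dim\xi$ vanish. For an anisotropic form $\phi$ over $k$, we have $w(\phi_K)=1$.

We say that $a\in K^\times$ is \emph{even} if $\form{a}$ is definite. This means that there is a divisor $B$ such that, near each $k$-point, $a$ is a unit times the square of a local equation of $B$. Then $|a|=|B|^2$ at all places, and $w(\form{a})=1+\lambda(a)$, where $\lambda(a):=[B]\in\Num^1(Z)$. The even elements form a group, on which $\lambda$ is a homomorphism vanishing on $k^\times$. Scaling by an even element preserves definiteness. If $\pi$ is an anisotropic Pfister form of dimension $d$ over $k$ and $a$ is even, then
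\begin{equation}\label{EQpfister}
w(a\pi)=(1+\lambda(a))^d=1+\lambda(a)^d.
\end{equation}

Let $h\colon T\to Z$ be a morphism of varieties with $T(k)\neq\emptyset$, and let $a$ be even. Near the image of a $k$-point of $T$, write $a=ub^2$ with $u$ a unit. The square class of $h^*u$ in $k(T)$ is independent of the choices, because $Z$ is normal. We denote it by $h^*a$. It is multiplicative in $a$ and compatible with composition of morphisms. As $\form{h^*a}$ is the generic fibre of the form induced on $h^*\OO(B)$, the element $h^*a$ is even and $\lambda(h^*a)=h^*\lambda(a)$. When $h$ is a $k$-point $x$, we write $a(x)$ for $h^*a$.

\begin{lemma}\label{LEMdiagonal}
Let $\xi\simeq\form{a_1,\dots,a_r}$ be definite. After passing to a cover, the following hold.
\begin{enumerate}
\item All the forms $\form{a_i:i\in S}$, with $S\subset\{1,\dots,r\}$, are definite, of class $\prod_{i\in S}(1+\lambda(a_i))$.
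\item If $\xi=\phi_K$ for a form $\phi$ over $k$, then $\phi_{k(T)}\simeq\form{h^*a_1,\dots,h^*a_r}$ for every $h\colon T\to Z$ as above.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathcal{E}$ be a lattice as in the definition, chosen to be the constant one in case (2). Let $e_1,\dots,e_r$ be an orthogonal basis with $\xi(e_i)=a_i$. We may assume that the fractional ideal generated by the local coordinates of each $e_i$ is invertible. Then $e_i$ spans a line subbundle $\mathcal{L}_i$ of $\mathcal{E}$. At a $k$-point, the fibres of the $\mathcal{L}_i$ are pairwise orthogonal lines in an anisotropic space. Hence $\mathcal{E}$ is the orthogonal sum of the $\mathcal{L}_i$ over a large open subset. This proves (1), and (2) follows by pulling back this decomposition.
\end{proof}

In particular, on a suitable cover, any finitely many subforms of a definite form are definite, any finitely many of its non-zero values are even, and $w$ is multiplicative on a given orthogonal decomposition. We will pass to such covers without further comment.

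\section{Enlarging a Pfister Divisor}\label{SECenlarging}

The goal of this section is the following result, which makes no reference to the ideals $I^n$.

\begin{theorem}\label{THMenlarging}
Let $k$ be as in \S\ref{SUBSECnumerical}, and let $\pi$ be a Pfister form of dimension $d$ over $k$. Let $m\geq 2$ be a power of $2$, and let $N\geq 4m$ be a multiple of $m$. If $\phi$ is an anisotropic $\pi$-multiple of dimension $Nd$ over $k$ with $\ii_1(\phi)\geq md$, then there is $\beta\in k^\times$ such that $\phi$ contains a $(\pi\otimes\form{1,\beta})$-multiple of dimension $2(m+1)d$.
\end{theorem}

We argue by contradiction. For the rest of the section, we fix $\pi$, $m$, $N$ and $\phi$ as in the statement, and we assume that
\begin{equation}\label{EQassumption}
\text{for no }\beta\in k^\times\text{ does }\phi\text{ contain a }(\pi\otimes\form{1,\beta})\text{-multiple of dimension }2(m+1)d.
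\end{equation}

\subsection{The Class of a Block}
Let $Z$ be a variety with $Z(k)\neq\emptyset$, let $K=k(Z)$, and set $\rho:=\pi\otimes\form{1,\beta}$ for some $\beta\in K^\times$. By a \emph{$\rho$-block} we mean a $\rho$-multiple $\omega\subset\phi_K$ of dimension $2md$. Two $\rho$-blocks need not be isometric, but we will show that they have the same class. We begin with blocks that differ in a single summand.

\begin{lemma}\label{LEMadjacent}
If $\omega=\omega_0\perp a\rho$ and $\omega'=\omega_0\perp a'\rho$ are $\rho$-blocks, then $w(\omega)=w(\omega')$ on a cover of $Z$.
\end{lemma}
\begin{proof}
We will find an even element $f$ with $a'\rho\simeq af\rho$ and $\lambda(f)^d=0$. By \eqref{EQpfister}, this gives $w(a'\rho)=w(a\rho)$, and hence the lemma.

\medskip\noindent\emph{Step 1: An identity.}
Write $\phi_K\simeq\omega\perp\psi$. Then $\psi$ is a non-zero $\pi$-multiple, and $a'\rho\subset a\rho\perp\psi$. By (Q4), after multiplying $a$ by an element of $D(\rho)$, we have $a'=a(1+\alpha)$ with $\alpha\in D(a\psi)$. Write $a\psi\simeq\alpha\pi\perp\psi_1$ with $\psi_1$ a $\pi$-multiple. The form
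$$\xi:=\pi\perp\beta\pi\perp\alpha\pi\perp\psi_1\simeq a(a\rho\perp\psi)$$
is definite and contains $(1+\alpha)\rho$. Since $\form{1,\alpha}\simeq\form{1+\alpha,\alpha(1+\alpha)}$, cancellation shows that $\beta(1+\alpha)$ is a value of $\alpha(1+\alpha)\pi\perp\beta\pi\perp\psi_1$. Writing $\pi=\form{1}\perp\pi'$, we obtain
\begin{equation}\label{EQrepresentation}
\beta(1+\alpha)=\alpha^2p+\beta t^2+\beta\pi'(z)+\alpha p+\gamma
\end{equation}
with $p\in D(\pi_K)\cup\{0\}$, $t\in K$, $z\in K^{d-1}$ and $\gamma\in D(\psi_1)\cup\{0\}$. Set
$$\Delta:=\alpha\beta-\alpha p-\gamma,\qquad g_\pm:=\alpha^2p+\beta(1\pm t)^2+\beta\pi'(z).$$
The elements $g_\pm$ are values of $\rho$. By \eqref{EQrepresentation}, we have $\beta+\Delta=\alpha^2p+\beta t^2+\beta\pi'(z)$. Hence $g_\pm=2\beta+\Delta\pm2\beta t$, and
\begin{equation}\label{EQproduct}
g_+g_-=\Delta^2+4\beta(\beta+\Delta-\beta t^2)=\Delta^2+4\beta^2\pi'(z)+4\alpha^2\beta p.
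\end{equation}

\medskip\noindent\emph{Step 2: Estimates at the places.}
If $\gamma\neq 0$, then (Q1) gives $\omega\perp(a\pi\otimes\form{\alpha,\gamma})\subset\phi_K$, and we pass to a cover on which Lemma \ref{LEMdiagonal} holds for a corresponding diagonalization of $\phi_K$. Now fix a place, with centre $x$, and set $M:=\max(|\alpha\beta|,|\alpha p+\gamma|)$. We claim that
\begin{equation}\label{EQclaim}
\max(|\Delta|^2,|\alpha^2\beta p|)=M^2.
\end{equation}
By \eqref{EQmax} we have $|\alpha p|\leq M$, so both terms on the left are at most $M^2$. Suppose that both are smaller. From $|\Delta|<M$ we get $|\alpha\beta|=M$, and hence $|\alpha p|<M$. Then $|\alpha\beta-\gamma|<|\alpha\beta|$, so $\gamma\neq 0$ and $\gamma(x)=\alpha(x)\beta(x)$. By Lemma \ref{LEMdiagonal} (2), the subform $\omega\perp(a\pi\otimes\form{\alpha,\gamma})$ now specializes at $x$ to a $(\pi\otimes\form{1,\beta(x)})$-multiple of dimension $2(m+1)d$ in $\phi$. This contradicts \eqref{EQassumption}, and the claim follows.

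Applying \eqref{EQmax} to $\rho=\form{1}\perp\pi'\perp\beta\pi$, we deduce from \eqref{EQproduct} and \eqref{EQclaim} that
\begin{equation}\label{EQproductvalue}
|g_+g_-|=\max(M^2,|\beta^2\pi'(z)|).
\end{equation}
In particular, $g_+\neq 0$. Next, let $G:=\max(|g_+|,|g_-|)$. Since $\max(|1+t|,|1-t|)=\max(1,|t|)$, we have
$$G=\max(|\beta|,|\alpha^2p|,|\beta t^2|,|\beta\pi'(z)|)$$
by \eqref{EQmax}. The five terms on the right of \eqref{EQrepresentation} are values of $\xi$ at pairwise orthogonal vectors, and $|1+\alpha|=\max(1,|\alpha|)$. Thus $|\beta|\leq G\leq|\beta(1+\alpha)|$. On the other hand, \eqref{EQproductvalue} gives $G\geq M\geq|\alpha\beta|$. It follows that $G=|\beta(1+\alpha)|$.

Set $f:=\beta(1+\alpha)/g_+$. As $\beta,g_+\in D(\rho)$, we have $a'\rho\simeq af\rho$. Moreover, $|f|=\max(1,|g_+g_-|/|g_+|^2)$. Using \eqref{EQproductvalue} and \eqref{EQnorm}, we find that at every place
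\begin{equation}\label{EQf}
|f|=\max\bigl(1,\ M/|g_+|,\ |u_1|,\dots,|u_{d-1}|\bigr)^2,\qquad\text{where }u_i:=\beta z_i/g_+.
\end{equation}

\medskip\noindent\emph{Step 3: The class $\lambda(f)$.}
We may assume that $f$ is even, say with divisor $B$. We may likewise assume that $\alpha\beta/g_+$ and $(\alpha p+\gamma)/g_+$ are even, with divisors $B_1$ and $B_2$, omitting the second element if it is zero. On a further cover, $\OO+\OO(-B_1)+\OO(-B_2)=\OO(-A)$ for a divisor $A$. Then $\max(1,M/|g_+|)=|2A|$ at every place, and \eqref{EQf} becomes
$$|B|=\max(|2A|,|u_1|,\dots,|u_{d-1}|).$$
By Lemma \ref{LEMlattices}, the row $(1,u_1,\dots,u_{d-1})$ defines a surjection
$$\OO(-2A)\oplus\OO^{\,d-1}\longrightarrow\OO(-B)$$
over a large open subset of a cover. The bundle $\OO(2A-B)\oplus\OO(-B)^{d-1}$ has a nowhere vanishing section there, so its top Chern class is zero in $\Num(Z)$. Modulo $2$, this class is $[B]^d=\lambda(f)^d$.
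\end{proof}

\begin{proposition}\label{PROPblocks}
If $\omega$ and $\omega'$ are any two $\rho$-blocks, then $w(\omega)=w(\omega')$ on a cover of $Z$.
\end{proposition}
\begin{proof}
Suppose that $\omega\simeq\omega_0\perp\omega_1$ and $\omega'\simeq\omega_0\perp\omega_1'$, where all summands are $\rho$-multiples and $\dim\omega_1=2rd$. This always holds with $r=m$. We argue by induction on $r$, the case $r=0$ being trivial. Write $\phi_K\simeq\omega\perp\psi$, and choose $a\in D(\omega_1')$. Then $a\rho\subset\omega_1\perp\psi$.

We first find a $\pi$-multiple $\psi_0\subset\psi$ of dimension $2d$ such that $a\rho\subset\omega_1\perp\psi_0$. By (Q4), there is $\alpha\in D(\psi)$ with $a\in D(\omega_1\perp\alpha\pi)$. Write $\psi\simeq\alpha\pi\perp\psi_1$ and $\omega_1\perp\alpha\pi\simeq a\pi\perp\eta$. Then $a\beta\in D(\eta\perp\psi_1)$. By (Q4) again, there is $\gamma\in D(\psi_1)$ with $a\beta\in D(\eta\perp\gamma\pi)$. By (Q1), the form $\psi_0:=\pi\otimes\form{\alpha,\gamma}$ has the required property.

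The complement of $a\rho$ in $\omega_1\perp\psi_0$ is a $\pi$-multiple with Witt index at least $(r-1)d$ over $K(\rho)$. By Proposition \ref{PROPmultiples}, after passing to a cover we have
$$\omega_1\perp\psi_0\simeq\omega_1''\perp\psi_0'',$$
where $\omega_1''$ is a $\rho$-multiple of dimension $2rd$ containing $a\rho$. Then $\omega'':=\omega_0\perp\omega_1''$ is a $\rho$-block. It shares the summand $\omega_0\perp a\rho$ with $\omega'$, so $w(\omega'')=w(\omega')$ by induction.

It remains to compare $\omega$ with $\omega''$. Remove common summands $b\rho$ from $\omega_1$ and $\omega_1''$ for as long as possible. By (Q1), the remaining forms $\theta$ and $\theta''$ have no common non-zero value, so $\theta\perp-\theta''$ is anisotropic. It is Witt equivalent to $\psi_0''\perp-\psi_0$, which has dimension $4d$. Hence $\dim\theta\leq 2d$, and Lemma \ref{LEMadjacent} gives $w(\omega)=w(\omega'')$.
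\end{proof}

\subsection{The Generic Block}
We can now derive a contradiction from \eqref{EQassumption}.

\begin{proof}[Proof of Theorem \ref{THMenlarging}]
After scaling, $\phi=\pi\perp\phi'$ with $\phi'$ a $\pi$-multiple. Let $P$ be the projective space of lines in the space of $\phi'$, and let $y$ be its hyperplane class. Then $\Num(P)=\mathbb{F}_2[y]/(y^{(N-1)d})$. Setting $s:=y^d$, we have
\begin{equation}\label{EQnonzero}
s^i\neq 0\quad\text{for }i\leq N-2.
\end{equation}
Let $\beta\in k(P)^\times$ be the value of $\phi'$ at a vector spanning the generic line. Since $\phi'$ is anisotropic, the tautological line bundle shows that $\beta$ is even, with $\lambda(\beta)=y$.

By (Q1), $\rho:=\pi\otimes\form{1,\beta}$ is a subform of $\phi_{k(P)}$. Thus $\phi$ is isotropic over $k(P)(\rho)$, and so has Witt index at least $md$ there. We apply Proposition \ref{PROPmultiples} to the complement of $\rho$. This gives a cover $\mu\colon Z\to P$ and a decomposition
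$$\phi_{k(Z)}\simeq\omega\perp\psi,\qquad\omega=\rho\otimes\form{a_1,\dots,a_m},\qquad a_1=1.$$
We may assume that Lemma \ref{LEMdiagonal} holds for a corresponding diagonalization. We view $\Num(P)$ as a subring of $\Num(Z)$.

We claim that $w(\omega)\in\Num(P)$. Let $h_1,h_2\colon T\to Z$ be morphisms of varieties with $\mu h_1=\mu h_2$. By Lemma \ref{LEMdescent}, it suffices to show that $h_1^*w(\omega)=h_2^*w(\omega)$, and we may assume that $T(k)\neq\emptyset$. Since $\beta$ is even on $P$, we have $h_1^*\beta=h_2^*\beta$. Set $\rho_T:=\pi\otimes\form{1,h_1^*\beta}$. By Lemma \ref{LEMdiagonal} (2), the forms $\rho_T\otimes\form{h_i^*a_1,\dots,h_i^*a_m}$, for $i=1,2$, are $\rho_T$-blocks. Their classes are $h_i^*w(\omega)$, so the claim follows from Proposition \ref{PROPblocks}.

Set $\lambda_i:=\lambda(a_i)$ and $\zeta_i:=(\lambda_i^2+y\lambda_i)^d$. Let $r_j\in\Num^{2jd}(Z)$ be the $j$th elementary symmetric function of the $\zeta_i$. By \eqref{EQpfister},
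$$w(\omega)=\prod_{i=1}^m(1+\lambda_i^d)(1+\lambda_i^d+s)=\prod_{i=1}^m(1+s+\zeta_i)=\sum_{j=0}^mr_j(1+s)^{m-j}.$$
Taking the component of degree $2jd$ and using the claim, we see by induction on $j$ that $r_j=\epsilon_js^{2j}$ with $\epsilon_j\in\mathbb{F}_2$.

Now let $\St$ be the endomorphism of $\Num(Z)$ attached to $y$ by Lemma \ref{LEMsteenrod}. We have $\St(y)=0$, and hence $\St(\zeta_i)=\zeta_i^2$ and $\St(r_j)=r_j^2$. For $j\geq 1$, it follows that
$$\epsilon_js^{4j}=r_j^2=\St(\epsilon_js^{2j})=0.$$
If $1\leq j\leq m-1$, then $4j\leq N-4$, so $\epsilon_j=0$ by \eqref{EQnonzero}. Also $r_m=0$, because $\zeta_1=0$. As $m$ is a power of $2$, we conclude that $w(\omega)=1+s^m$.

Since $w(\omega)w(\psi)=w(\phi_{k(Z)})=1$, we get $w(\psi)=\sum_{i\geq0}s^{im}$. The component of $w(\psi)$ of degree $(N-m)d$ is therefore $s^{N-m}$, which is non-zero by \eqref{EQnonzero} because $m\geq 2$. But $\dim\psi=(N-2m)d$, so this component must vanish. This contradiction proves the theorem.
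\end{proof}

\section{Proofs of Theorems \ref{THMmain} and \ref{THMquarter}}\label{SECproofs}

The two theorems have the following common core.

\begin{proposition}\label{PROPheighttwo}
Let $n\geq 2$, and let $q$ be an anisotropic form of dimension $2^n$ or $2^n+2^{n-1}$ over $F$. Suppose that the Witt index of $q$ over every extension of $F$ is $0$, $2^{n-2}$ or $\frac12\dim q$. Then $q$ is divisible by an $(n-2)$-fold Pfister form over some extension of $F$ of odd degree.
\end{proposition}
\begin{proof}
We may replace $F$ with a field $k$ as in \S\ref{SUBSECnumerical} which is a union of extensions of odd degree. Suppose that $q$ is divisible by a Pfister form $\pi$ of dimension $d<2^{n-2}$. Theorem \ref{THMenlarging} applies with $m=2^{n-2}/d$ and $N\in\{4m,6m\}$. It gives an anisotropic Pfister form $\rho$ of dimension $2d$ such that $q_{k(\rho)}$ has Witt index at least $(m+1)d>2^{n-2}$. Then $q_{k(\rho)}$ is hyperbolic, and $q$ is divisible by $\rho$ by (Q2). Starting from $\pi=\form{1}$ and repeating this step, we obtain the result.
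\end{proof}

\begin{proof}[Proof of Theorem \ref{THMmain}]
By Theorem \ref{THMgap}, Proposition \ref{PROPheighttwo} applies to $q$. Over an extension $E$ of odd degree, we therefore have $q_E\simeq\pi\otimes\sigma$ with $\pi$ an $(n-2)$-fold Pfister form and $\dim\sigma=6$. Let $\delta$ be the signed discriminant of $\sigma$. The form $\pi\otimes\form{1,-\delta}$ is congruent to $q_E$ modulo $I^n(E)$, so it lies in $I^n(E)$. Its dimension is $2^{n-1}$, so it is hyperbolic, and $\delta\pi\simeq\pi$. Multiplying one diagonal entry of $\sigma$ by $\delta$ turns $\sigma$ into an Albert form without changing $\pi\otimes\sigma$.
\end{proof}

For the next two proofs, we recall some properties of Scharlau's transfer (\cite[\S\S 20--21]{EKM}). Let $E=F(c)$ have odd degree $e$, and let $\ell\colon E\to F$ be the linear functional with $\ell(1)=1$ and $\ell(c^i)=0$ for $0<i<e$. Then $\ell_*\colon W(E)\to W(F)$ is $W(F)$-linear and maps $I^n(E)$ into $I^n(F)$. Moreover, $\ell_*\form{1}=\form{1}$ and $\ell_*\form{c}=\form{N_{E/F}(c)}$ in $W(F)$.

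\begin{proof}[Proof of Corollary \ref{CORsimilar}]
Similar forms in $I^n(F)$ are clearly congruent modulo $I^{n+1}(F)$. Hoffmann has proved the converse for anisotropic forms of dimension $2^n+2^{n-1}$ that are Witt equivalent to sums of two scalar multiples of $n$-fold Pfister forms (\cite[Prop. 1]{Hoffmann3} together with Theorem \ref{THMgap}; see \cite[\S 1]{Lorenz}). The product of an $(n-2)$-fold Pfister form and an Albert form is of this kind. Thus, if $q\equiv q'$ modulo $I^{n+1}(F)$, Theorem \ref{THMmain} gives an extension $E/F$ of odd degree and $c\in E^\times$ with $q_E\simeq cq'_E$. By Springer's theorem, we may assume that $E=F(c)$. Applying $\ell_*$, we get $q\simeq N_{E/F}(c)q'$.
\end{proof}

In the situation of Theorem \ref{THMquarter}, the class of $q$ modulo $I^n$ singles out a Pfister form, and this allows us to descend to $F$. The descent of that Pfister form is an instance of a result of Rost (\cite{Rost}); we include the short argument.

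\begin{proof}[Proof of Theorem \ref{THMquarter}]
We may assume that $n\geq 3$ and $1\in D(q)$. Let $\ii_1,\dots,\ii_h$ be the higher Witt indices of $q$. Karpenko has shown in \cite{Karpenko2} that if $\ii_1+2(\ii_2+\cdots+\ii_h)$ is not a power of $2$, then the $2$-adic order of $\ii_1$ is at most that of some $\ii_j$ with $j\geq 2$. Here $\ii_1=\ii_2+\cdots+\ii_h=2^{n-2}$, so $h=2$. By Proposition \ref{PROPheighttwo}, there is an extension $E/F$ of odd degree with $q_E\simeq\pi\otimes\sigma$, where $\pi$ is an $(n-2)$-fold Pfister form and $\dim\sigma=4$.

It suffices to descend the existence of such a decomposition when $E/F$ is purely inseparable, and when it is separable. In the first case, every square class of $E$ comes from $F$, and Springer's theorem finishes the proof. So assume that $E/F$ is separable, and let $\ell$ be as above.

Let $\delta$ be the discriminant of $\sigma$, and set $\rho:=\pi\otimes\form{1,-\delta}$. Then $q_E\equiv\rho$ modulo $I^n(E)$. The form $\rho$ is anisotropic, since otherwise $q_E$ would be similar to a Pfister form, and $\ii_1(q)$ would be $2^{n-1}$. Let $\theta$ be the anisotropic part of $\ell_*\rho$. Applying $\ell_*$ to the congruence gives $q\equiv\theta$ modulo $I^n(F)$.

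Over each field factor of $E\otimes_FE$, the two pull-backs of $\rho$ are $(n-1)$-fold Pfister forms congruent to $q$ modulo $I^n$. They are therefore isometric. Base change and the projection formula now give $[\theta_E]=[\rho]\cdot[\ell_*\form{1}]_E=[\rho]$. By Springer's theorem, $\theta_E\simeq\rho$, and $\theta$ represents $1$ and is hyperbolic over $F(\theta)$. Hence $\theta$ is an $(n-1)$-fold Pfister form.

The form $q\perp-\theta$ is isotropic, has dimension $2^n+2^{n-1}$, and represents a non-zero element of $I^n(F)$. By Theorem \ref{THMgap}, it is Witt equivalent to $b\tau$ for some $b\in F^\times$ and some anisotropic $n$-fold Pfister form $\tau$. Thus $q$ is the anisotropic part of $\theta\perp b\tau$, which consequently has Witt index $2^{n-2}$. By the Elman--Lam linkage theorem (see \cite[Lem. 3.2]{Hoffmann1}), two anisotropic Pfister forms for which such a sum has Witt index $2^r$ have a common $r$-fold Pfister divisor. Let $\pi_0$ be a common $(n-2)$-fold Pfister divisor of $\theta$ and $\tau$. Then $q$ is hyperbolic over $F(\pi_0)$, and so is divisible by $\pi_0$.
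\end{proof}

\section{Splitting over a Quadratic Extension}\label{SECquadratic}

We finally prove Theorem \ref{THMquadratic}. As in the proof of Springer's theorem, we lower the degree of an odd extension step by step. The step uses the Riemann--Roch theorem, in the spirit of the work of Colliot-Th\'el\`ene and Coray on conic bundles (\cite{CTC}).

\begin{proof}[Proof of Theorem \ref{THMquadratic}]
We may assume that $q=\form{1}\perp q'$. Call an extension $E/F$ of odd degree \emph{good} if $q$ becomes hyperbolic over a quadratic extension of $E$. Good extensions exist by Theorem \ref{THMmain}. As every finite extension is a tower of simple ones, we may assume that there is a good simple extension. Suppose that $F$ is not good, and let $E=F[t]/(p)$ be a good simple extension of least degree $e>1$, with $p$ monic.

\medskip\noindent\emph{Step 1: A curve.}
Let $q$ be hyperbolic over $E(\sqrt a)$. By (Q2) and (Q1), we have $-a\in D(q'_E)$. Lift a vector representing $-a$ to a polynomial vector $z(t)$ of degree at most $e-1$. Let $b\in F[t]$ be the square-free polynomial obtained from $-q'(z(t))$ by removing monic square factors. Then $p\nmid b$, and $q$ is hyperbolic over $E(\sqrt b)$.

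Since $q$ is anisotropic, $b$ has even degree $2\delta\leq 2e-2$, and its leading coefficient $b_\infty$ is not a square. Since $q'$ remains anisotropic over extensions of odd degree, $b$ has no irreducible factor of odd degree. Finally, $\delta\geq 1$, for otherwise $q$ would be hyperbolic over $F(\sqrt b)$ by Springer's theorem.

Let $C$ be the regular projective curve with function field $L=F(t)(\sqrt b)$. The direct image of $\OO_C$ on $\mathbb{P}^1$ is $\OO\oplus\OO(-\delta)$, so $\chi(\OO_C)=2-\delta$. There is a single point $\infty\in C$ above $t=\infty$. It has uniformizer $1/t$ and residue field $F_\infty=F(\sqrt{b_\infty})$.

\medskip\noindent\emph{Step 2: A vector bundle.}
The form $q_L$ is isotropic. By Theorem \ref{THMgap}, it is Witt equivalent to a form $\tau$ of dimension $2^n$. Recall that a form over a discretely valued field has a unimodular lattice if its second residue vanishes in the Witt group. Thus $\tau$ has a unimodular lattice at every closed point $x\in C$, with reduction Witt equivalent to $q_{F(x)}$. At $\infty$ this reduction is not hyperbolic, since $F$ is not good, and so it is anisotropic by Theorem \ref{THMgap}. Hence $\tau$ is anisotropic, and all its non-zero values have even order at $\infty$.

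Now consider $p\tau$. Its second residue at a point above $p$ is the class of $q$ over $E(\sqrt b)$, which is zero. At all other finite points, $p$ is a unit. Let $j$ be the odd one of the two integers $\delta-1$ and $\delta$. Since $e-j$ is even, $t^{-j}p\tau$ has a unimodular lattice at $\infty$, whose reduction $\theta$ is Witt equivalent to $q_{F_\infty}$. Gluing local lattices, we obtain a vector bundle $\mathcal{E}$ of rank $2^n$ on $C$ on which $p\tau$ is non-degenerate with values in $\OO_C(j\infty)$. As $\infty$ has degree $2$, we have $\deg\mathcal{E}=2^nj$. The Riemann--Roch theorem gives
$$\dim_FH^0(C,\mathcal{E})\geq 2^n(j+2-\delta).$$

We claim that there is a non-zero section $u$ of $\mathcal{E}$ with $p\tau(u)\in F[t]$. The value of any section lies in $H^0(C,\OO_C(j\infty))$, so it has the form $f+c\sqrt b$ with $f\in F[t]$, $\deg f\leq j$ and $c\in F$. If $j=\delta-1$, then necessarily $c=0$, and any non-zero section will do.

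Suppose that $j=\delta$. Then $c=\ell(\theta(u(\infty)))$, where $\ell\colon F_\infty\to F$ is the functional with $\ell(1)=0$ and $\ell(\sqrt{b_\infty})=1$. The transfer $\ell_*\theta$ is hyperbolic, because the Witt class of $\theta$ comes from $F$. The fibre $\mathcal{E}(\infty)$ has dimension $2^{n+1}\leq\dim_FH^0(C,\mathcal{E})$ over $F$. The evaluation map $H^0(C,\mathcal{E})\to\mathcal{E}(\infty)$ therefore has a non-zero kernel or is surjective. In both cases some non-zero section has $c=0$, proving the claim.

\medskip\noindent\emph{Step 3: A smaller good extension.}
The polynomial $f:=p\tau(u)$ is non-zero, and $\deg f\leq\delta<e$. Its degree is odd, because $\tau(u)$ has even order at $\infty$. Hence $f$ has an irreducible factor $p_1$ of odd degree and odd multiplicity. Set $E_1:=F[t]/(p_1)$, and let $x\in C$ be a point above $p_1$. As $p_1\nmid b$, the element $p_1$ is a uniformizer at $x$, and $F(x)=E_1(\sqrt b)$.

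The unimodular form $p\tau$ on $\mathcal{E}_x$ takes the value $f$, which has odd order at $x$. Its reduction is therefore isotropic. This reduction has dimension $2^n$, and, since $p$ is a unit at $x$, it is Witt equivalent to a scalar multiple of $q_{F(x)}$. By Theorem \ref{THMgap}, $q_{F(x)}$ is hyperbolic. Thus $E_1$ is good and has degree less than $e$, a contradiction.
\end{proof}

\begin{remark}\label{REModd}
By Theorem \ref{THMmain}, Conjecture \ref{CONJ} is equivalent to the assertion that its conclusion descends along extensions of odd degree. Theorem \ref{THMquadratic} descends one binary factor of the Pfister divisor, but we do not know how to descend the remaining ones. Extensions of odd degree are essential to our use of $\Num(Z)$ and of Theorem \ref{THMCTL}. In the latter they cannot be avoided in general, already for systems of three forms (see the final remark of \cite{CTL}).
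\end{remark}

\end{document}
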